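\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}

\title[On the gap to the Moore bound]{On the gap between the maximum order of graphs and the Moore bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph of maximum degree $\Delta$ and diameter $k$ has at most $M=1+\Delta+\Delta(\Delta-1)+\dots+\Delta(\Delta-1)^{k-1}$ vertices, and this bound was recently shown to be asymptotically tight for fixed $k$. We prove that it is nevertheless missed by a power of itself: there is an absolute constant $c>0$ such that, for every $k\ge3$ and all sufficiently large $\Delta$, every such graph has at most
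\[M-M^{c}\]
vertices. Any $c<1/3$ is admissible once $k$ is large. This gives a polynomial answer to a question of Bermond and Bollob\'as (1981). We also prove that cages of large degree exceed their Moore bound by a fixed power of it, for every girth $g\ge7$ other than $8$, $10$ and $12$. The proofs combine a discriminant inequality for the eigenvalues of large algebraic degree with Diophantine approximation for those of small degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $N(\Delta,k)$ be the largest order of a graph with maximum degree at most $\Delta\ge3$ and diameter at most $k\ge2$. Determining this number is the degree--diameter problem; see the survey \cite{MS}. A breadth-first search shows that $N(\Delta,k)$ is at most the \emph{Moore bound}
\[M(\Delta,k):=1+\Delta\sum_{i=0}^{k-1}(\Delta-1)^i .\]
If such a graph has $n$ vertices, then $M(\Delta,k)-n$ is its \emph{defect}.

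In sparse graph classes the Moore bound is far from the truth. Nevo, Pineda-Villavicencio and Wood \cite{NPW} used separators to replace it by $O((\Delta-1)^{\lfloor k/2\rfloor})$ for graphs of large degree on a fixed surface, and the same exponent is correct for graphs of bounded arboricity \cite{PW}. For unrestricted graphs the leading term cannot be improved: Cames van Batenburg and Korsky \cite{CK} recently proved that $N(\Delta,k)=(1-o(1))M(\Delta,k)$ for every fixed $k$. What remains of the problem for fixed diameter is the size of the smallest defect.

Lower bounds on the defect have been hard to obtain. Hoffman and Singleton \cite{HS}, Bannai and Ito \cite{BI73} and Damerell \cite{Dam} showed that defect $0$ requires $k=2$ and $\Delta\in\{3,7,57\}$. Defect $1$ is impossible \cite{EFH,BI81}, and defect $2$ has been excluded for many parameters; see \cite{FMP,MS}. In 1981 Bermond and Bollob\'as \cite{BB} asked whether $M(\Delta,k)-N(\Delta,k)$ takes arbitrarily large values. Exoo, Jajcay, Ma\v{c}aj and \v{S}ir\'a\v{n} \cite{EJMS} showed that it does if only vertex-transitive graphs are allowed, and Filipovski and Jajcay \cite{FJ} related the general question to Ramanujan graphs. We are not aware of an earlier lower bound, for any diameter, that grows like a power of $\Delta$.

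Our main result gives such a bound for every diameter $k\ge3$, with an exponent linear in $k$.

\begin{thm}\label{thm:defect}
There is an absolute constant $c>0$ such that, for every $k\ge3$ and every $\Delta$ sufficiently large in terms of $k$,
\[N(\Delta,k)\le M(\Delta,k)-M(\Delta,k)^{c}.\]
Moreover, for every $\epsilon>0$ there is an integer $k_0$ such that $c$ may be replaced by $1/3-\epsilon$ whenever $k\ge k_0$.
\end{thm}

The same method applies to the cage problem, which is surveyed in \cite{EJ}. Let $n(\Delta,g)$ be the smallest order of a $\Delta$-regular graph of girth at least $g$. Here the Moore bound is a lower bound:
\[n(\Delta,g)\ge M^*(\Delta,g):=\begin{cases}M(\Delta,k)&\text{if $g=2k+1$,}\\ 2\sum_{i=0}^{k}(\Delta-1)^i&\text{if $g=2k+2$.}\end{cases}\]
The amount by which the order of a graph exceeds this bound is its \emph{excess}. By the results above and the theorem of Feit and Higman \cite{FH}, the excess is positive for every $g\ge7$ other than $8$ and $12$. Small excess has been ruled out in many cases \cite{BI81,BiIt}, and Biggs \cite{Big} showed that the smallest excess of a vertex-transitive graph can be arbitrarily large.

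\begin{thm}\label{thm:excess}
There is an absolute constant $c>0$ such that, for every $g\ge7$ with $g\notin\{8,10,12\}$ and every $\Delta$ sufficiently large in terms of $g$,
\[n(\Delta,g)\ge M^*(\Delta,g)+M^*(\Delta,g)^{c}.\]
Moreover, for every $\epsilon>0$ there is an integer $g_0$ such that $c$ may be replaced by $1/3-\epsilon$ whenever $g\ge g_0$.
\end{thm}

The girths $8$ and $12$ are true exceptions, because generalised quadrangles and hexagons attain the Moore bound whenever $\Delta-1$ is a prime power.

We start, as do \cite{HS,FH,BI73,Dam,BI81}, from a polynomial identity for the adjacency matrix. When the defect is $0$, this identity leaves $k$ possible nontrivial eigenvalues, and one can study their multiplicities. When the defect is a power of $\Delta$, it only confines the eigenvalues to $k$ short intervals, and we have no control over their number or their algebraic degrees. However, the girth determines the proportion of eigenvalues in each interval, and these proportions are unequal. We show that algebraic integers cannot be distributed in this way.

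Eigenvalues of large degree must be spread fairly evenly among the intervals, since discriminants and resultants are integers. This idea goes back to Schur \cite{Schur} and Fekete \cite{Fek}; see Serre \cite{Ser} for its asymptotic form. Conjugates of eigenvalues in short intervals also play a part in the proof of the Bannai--Ito conjecture \cite{BDKM}. Eigenvalues of small degree escape this argument, but their power sums give integer points very close to fixed algebraic curves. For large $k$ we control these points with Schmidt's Subspace Theorem, choosing the linear forms by their order of vanishing, as Corvaja and Zannier do in \cite{CZ}.

Section~\ref{sec:clusters} contains these two arguments. Section~\ref{sec:proofs} deduces Theorems~\ref{thm:defect} and~\ref{thm:excess}, and Section~\ref{sec:conclusion} describes the cases that we leave open.

\section{Clustered eigenvalues of regular graphs}
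\label{sec:clusters}

From now on $k\ge3$ is fixed and $q:=\Delta-1$. Asymptotic notation refers to $q\to\infty$, and implied constants may depend on any quantity that does not vary with $q$. Put $h:=k+1$ and, for $1\le j\le k$,
\[\theta_j:=\frac{\pi j}{h},\qquad a_j:=2\cos\theta_j,\qquad m_j:=\frac{2\sin^2\theta_j}{h}=\frac{1-\cos2\theta_j}{h}=\frac{4-a_j^2}{2h}.\]
The vector $m=(m_1,\dots,m_k)$ satisfies
\begin{equation}\label{eq:m}
\sum_j m_j=1\qquad\text{and}\qquad\sum_j m_j\cos2\theta_j=-\frac12 .
\end{equation}
We write $\one$ for an all-ones vector and $\|\cdot\|$ for the Euclidean norm.

Define polynomials with integer coefficients by
\[H_{-1}:=0,\qquad H_0:=1,\qquad H_{i+1}:=xH_i-qH_{i-1},\qquad F_i:=H_i+H_{i-1}.\]
For $i\ge0$ both $H_i$ and $F_i$ are monic of degree $i$. We have $H_i(x)=q^{i/2}U_i(x/\sqrt q)$, where $U_i$ is the polynomial given by $U_i(2\cos\theta)=\sin((i+1)\theta)/\sin\theta$.

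Let $A$ be the adjacency matrix of a $\Delta$-regular graph, and let $A_i$ be the matrix that counts non-backtracking walks of length $i$. Then $A_2=A^2-\Delta I$, and $A_{i+1}=AA_i-qA_{i-1}$ for $i\ge2$. This gives the standard identities
\begin{equation}\label{eq:walks}
H_i(A)=A_i+A_{i-2}+A_{i-4}+\cdots\qquad\text{and}\qquad F_i(A)=A_i+A_{i-1}+\dots+A_0 .
\end{equation}
The eigenvalues of the graph are those of $A$, and they are always counted with multiplicity.

\begin{lem}\label{lem:roots}
Let $P\in\{F_k,H_k\}$. For large $q$ the roots of $P$ are $\lambda_j=\sqrt q\,y_j(1/\sqrt q)$ for $1\le j\le k$, where each $y_j$ is a function, independent of $q$, that is analytic at $0$ and has real algebraic Taylor coefficients. Moreover,
\[\lambda_j=\begin{cases}a_j\sqrt q&\text{if $P=H_k$,}\\ a_j\sqrt q-m_j+o(1)&\text{if $P=F_k$,}\end{cases}\]
and, uniformly for all real $x$,
\begin{equation}\label{eq:near}
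\min_j|x-\lambda_j|=O\big(q^{-(k-1)/2}\,|P(x)|\big).
\end{equation}
\end{lem}

\begin{proof}
The roots of $U_k$ are $a_1,\dots,a_k$, and they are simple. If $P=H_k$, let $y_j$ be the constant $a_j$. If $P=F_k$, let $y_j(s)$ be the solution of $U_k(y)+sU_{k-1}(y)=0$ with $y_j(0)=a_j$. By the implicit function theorem it is analytic at $0$, and its Taylor coefficients lie in $\Q(a_j)$. Since $U_{k-1}(a_j)=(-1)^{j+1}$ and $U_k'(a_j)=(-1)^{j+1}h/(2\sin^2\theta_j)$, we have $y_j'(0)=-m_j$. Finally, in the product $P(x)=\prod_j(x-\lambda_j)$ every factor other than the smallest has absolute value $\Omega(\sqrt q)$. This gives \eqref{eq:near}.
\end{proof}

Let $P\in\{F_k,H_k\}$ and $0\le\gamma<(k-1)/2$. A \emph{$(P,\gamma)$-sequence} is an infinite sequence of regular graphs, with degrees $\Delta=q+1$ tending to infinity and orders denoted by $n$, such that
\begin{itemize}
\item each graph has girth greater than $2\lceil k/2\rceil$, and
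\item all but $o(n)$ of its eigenvalues $\lambda$ satisfy $|P(\lambda)|\le q^{\gamma+o(1)}$.
\end{itemize}
Fix a function $o(1)$ for which the second condition holds. Call an eigenvalue \emph{good} if it satisfies the resulting inequality, and \emph{bad} otherwise. Put
\[\beta:=\frac{k-1}{2}-\gamma>0 .\]
By \eqref{eq:near}, each good eigenvalue is within $q^{-\beta+o(1)}$ of some $\lambda_j$. The good eigenvalues close to $\lambda_j$ form the \emph{$j$th cluster}. We will show that $(P,\gamma)$-sequences do not exist when $\gamma$ is small. The first step is to find the sizes of the clusters.

\begin{lem}\label{lem:weights}
In a $(P,\gamma)$-sequence the $j$th cluster contains $(m_j+o(1))n$ eigenvalues.
\end{lem}

\begin{proof}
Let $\ell:=\lceil k/2\rceil$. By \eqref{eq:walks} and the girth condition, the diagonal entries of $H_i(A)$ are $0$ or $1$ for $i\le2\ell$. Hence
\begin{equation}\label{eq:moments}
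\frac1n\sum_\lambda U_i(\lambda/\sqrt q)=\begin{cases}1&\text{if $i=0$,}\\ o(1)&\text{if $1\le i\le2\ell$.}\end{cases}
\end{equation}
In particular $\frac1n\sum_\lambda(\lambda/\sqrt q)^{2\ell}=O(1)$. Since $k-1<2\ell$, H\"older's inequality shows that the bad eigenvalues contribute $o(1)$ to \eqref{eq:moments} for $i\le k-1$. Thus, if the $j$th cluster has size $p_jn$, then $\sum_jp_jU_i(a_j)$ tends to $1$ for $i=0$ and to $0$ for $1\le i\le k-1$. These limits are the exact values of
\[\sum_jm_jU_i(a_j)=\frac2h\sum_j\sin\theta_j\,\sin((i+1)\theta_j).\]
The $k\times k$ matrix $(U_i(a_j))$ is invertible, because the $a_j$ are distinct and $U_i$ has degree $i$. Therefore $p_j\to m_j$.
\end{proof}

The next lemma splits $m$ into the contribution of the eigenvalues of bounded algebraic degree and a remainder $\nu$, and gives a restriction on each part.

\begin{lem}\label{lem:split}
Given a $(P,\gamma)$-sequence, there are a set $\mathcal V\subseteq\Z_{\ge0}^k$, positive numbers $\omega_v$ for $v\in\mathcal V$, and a vector $\nu\in\R_{\ge0}^k$ such that
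\begin{gather}
m=\nu+\sum_{v\in\mathcal V}\omega_v\,v,\label{eq:split}\\
(k-2\gamma)\,\|\nu\|^2\le\Big(\sum_j\nu_j\Big)^2,\label{eq:energy}
\end{gather}
and there is a subsequence along which every $v\in\mathcal V$ satisfies
\begin{equation}\label{eq:traces}
\dist\Big(\sum_jv_j\lambda_j,\Z\Big)\le q^{-\beta+o(1)},\qquad
\dist\Big(\sum_jv_j\lambda_j^2,\Z\Big)\le q^{1/2-\beta+o(1)} .
\end{equation}
\end{lem}

\begin{proof}
Write the characteristic polynomial of $A$ as a product of monic irreducible polynomials in $\Z[x]$, with repetitions. Say that a factor has \emph{pattern} $v\in\Z^k_{\ge0}$ if all its roots are good and exactly $v_j$ of them lie in the $j$th cluster for each $j$. There are countably many patterns. So we may pass to a subsequence along which, for every $v$, the number of factors with pattern $v$, divided by $n$, tends to a limit $\omega_v$. Let $\mathcal V:=\{v:\omega_v>0\}$.

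If $v\in\mathcal V$, then every sufficiently late graph in the subsequence has a factor with pattern $v$. The sum of the roots of this factor is an integer, and so is the sum of their squares. Since $\lambda_j=O(\sqrt q)$, this gives \eqref{eq:traces}.

Now fix a positive integer $D$, and let $\Lambda$ be the multiset of eigenvalues of algebraic degree greater than $D$. Only $o(n)$ factors have a bad root, so those of them with degree at most $D$ have $o(n)$ roots in total. By Lemma~\ref{lem:weights}, the $j$th cluster therefore contains $(\nu^D_j+o(1))n$ members of $\Lambda$, where
\[\nu^D:=m-\sum_{v\in\mathcal V:\ v_1+\dots+v_k\le D}\omega_v\,v .\]
The vectors $\nu^D$ are nonnegative and do not increase with $D$. Their limit $\nu$ satisfies \eqref{eq:split}.

Let $\Pi$ be the product of $\lambda-\lambda'$ over all ordered pairs of members of $\Lambda$ with different values. It is a nonzero algebraic integer. It is rational, because conjugate eigenvalues have the same degree and the same multiplicity. Hence $|\Pi|\ge1$. Put $\sigma_D:=\sum_j\nu^D_j$. The pairs in the product are of three kinds.
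\begin{itemize}
\item There are $o(n^2)$ pairs with a bad member. Each has $|\lambda-\lambda'|\le2\Delta$.
\item There are $(\sigma_D^2-\|\nu^D\|^2+o(1))n^2$ pairs with members in different clusters. Each has $|\lambda-\lambda'|=O(\sqrt q)$.
\item There are at least $(\|\nu^D\|^2-1/D-o(1))n^2$ pairs with both members in one cluster. Indeed, each value in $\Lambda$ has multiplicity at most $n/D$, so at most $n^2/D$ ordered pairs have equal values. Each pair of this kind has $|\lambda-\lambda'|\le q^{-\beta+o(1)}<1$.
\end{itemize}
Consequently
\[0\le\frac{\log|\Pi|}{n^2\log q}\le\frac12\big(\sigma_D^2-\|\nu^D\|^2\big)-\beta\Big(\|\nu^D\|^2-\frac1D\Big)+o(1).\]
Let $q\to\infty$ and then $D\to\infty$. Since $2\beta+1=k-2\gamma$, we obtain \eqref{eq:energy}.
\end{proof}

We first treat $\gamma=0$. For $H_k$ we use Roth's theorem \cite{Roth}: if $\alpha$ is a real irrational algebraic number and $\eta>0$, then only finitely many positive integers $q$ satisfy $\dist(q\alpha,\Z)\le q^{-1-\eta}$.

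\begin{thm}\label{thm:zero}
There is no $(F_k,0)$-sequence for $k\ge3$, and there is no $(H_k,0)$-sequence for $k\ge6$.
\end{thm}

\begin{proof}
Suppose that there is such a sequence. Apply Lemma~\ref{lem:split} and pass to the subsequence that it provides. Here $\beta=(k-1)/2$. Inequality \eqref{eq:energy} says that $k\|\nu\|^2\le(\sum_j\nu_j)^2$, so $\nu$ is a multiple of $\one$ by the equality case of the Cauchy--Schwarz inequality. Let $W$ be the real span of $\mathcal V\cup\{\one\}$. By \eqref{eq:split}, we have $m\in W$.

The integer vectors that satisfy \eqref{eq:traces} form an additive group. This group contains $\mathcal V$, and it contains $\one$ because $P$ is monic with integer coefficients. Every rational vector in $W$ is a rational combination of finitely many members of $\mathcal V\cup\{\one\}$. Hence, for every $v\in W\cap\Q^k$, there is a positive integer $L$ such that $Lv$ satisfies \eqref{eq:traces}.

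We claim that $m\in\Q^k$. If $P=H_k$, let $W':=W$. If $P=F_k$, let $W'$ consist of the vectors $v\in W$ with $v_j=v_{h-j}$ for all $j$. In both cases $W'$ contains $m$ and has a basis of rational vectors. Let $v$ be a member of such a basis, and choose $L$ as above.

If $P=H_k$, then $\sum_jv_j\lambda_j^2=q\sum_jv_ja_j^2$, and $1/2-\beta\le-2$ since $k\ge6$. By \eqref{eq:traces} and Roth's theorem, $\sum_jv_ja_j^2$ is rational. Since $m_j=(4-a_j^2)/(2h)$, so is $\langle v,m\rangle$.

If $P=F_k$, then $\sum_jv_ja_j=0$, because $a_{h-j}=-a_j$. Lemma~\ref{lem:roots} gives $\sum_jv_j\lambda_j=-\langle v,m\rangle+o(1)$. By \eqref{eq:traces}, the number $L\langle v,m\rangle$ is an integer.

So in both cases $m$ lies in $W'$ and has rational inner product with every member of a rational basis of $W'$. The Gram matrix of this basis is rational and invertible, and the claim follows.

In particular, $\cos(2\pi/h)=1-hm_1$ is rational. The algebraic integer $2\cos(2\pi/h)$ is then an integer, and as $h\ge4$ we get $h\in\{4,6\}$. Only $P=F_3$ and $P=F_5$ remain.

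\smallskip
\noindent{\bf Case 1:} $P=F_3=x^3+x^2-q(2x+1)$.

Here $m=(1/4,1/2,1/4)$. An eigenvalue $\lambda$ in the second cluster is $O(1)$ and has $|F_3(\lambda)|\le q^{o(1)}$, so $|2\lambda+1|\le q^{-1+o(1)}$. The other good eigenvalues have $|2\lambda+1|=O(\sqrt q)$, and the bad ones have $|2\lambda+1|=O(q)$. By Lemma~\ref{lem:weights},
\[|\det(2A+I)|\le q^{(-1/2+1/4+o(1))n}<1 .\]
This is impossible, since the determinant is an odd integer.

\smallskip
\noindent{\bf Case 2:} $P=F_5=q^2(3x+1)-qx^2(4x+3)+x^4(x+1)$.

Here $\beta=2$ and $12m=(1,3,4,3,1)$, so $v:=12m-\one=(0,2,3,2,0)$ lies in $W$. The root $\lambda_3$ is bounded. The equation $F_5(\lambda_3)=0$ gives first $3\lambda_3+1=O(1/q)$, and then
\[3\lambda_3=-1+\frac{5}{27q}+O(q^{-2}).\]
Next, substituting $q=x^2+x/2-1/8$ into the formula for $F_5$ gives $(1-5x)/64$. So $F_5=O(\sqrt q)$ at both solutions $x$ of this quadratic equation. These solutions are $\pm\sqrt q+O(1)$ and have sum $-1/2$. By \eqref{eq:near}, they are within $O(q^{-3/2})$ of $\lambda_2$ and $\lambda_4$. Hence
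\[\sum_jv_j\lambda_j=-2+\frac{5}{27q}+O(q^{-3/2}).\]
For each fixed positive integer $L$, the distance from $L\sum_jv_j\lambda_j$ to $\Z$ thus has order $1/q$. This contradicts \eqref{eq:traces}.
\end{proof}

When $\gamma>0$ the vector $\nu$ need not be a multiple of $\one$, and we need information about each pattern separately. We obtain it from the following result.

\begin{lem}[Subspace Theorem, {\cite[Ch.~VI]{Schmidt}}]\label{lem:subspace}
Let $L_1,\dots,L_r$ be linearly independent linear forms in $r\ge2$ variables with real algebraic coefficients, and let $\eta>0$. The nonzero vectors $z\in\Z^r$ with $|L_1(z)\cdots L_r(z)|<\|z\|^{-\eta}$ lie in finitely many proper subspaces of $\Q^r$.
\end{lem}

\begin{lem}\label{lem:degree}
Let $f(t)=\alpha t^2+\alpha_1t+\alpha_2+\alpha_3t^{-1}+\cdots$ be a series with real algebraic coefficients that converges for large $t$. If $\dist(f(\sqrt q),\Z)\le q^{-13}$ for infinitely many positive integers $q$, then $\alpha$ has degree at most $6$ over $\Q$.
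\end{lem}

\begin{proof}
The polynomials $R(X,Y)$ of total degree at most $6$ form a space of dimension $28$ over the field of real algebraic numbers. For each of them $R(f(t),t^2)$ is a series in $t^{12},t^{11},\dots$, whose coefficients are algebraic and depend linearly on $R$. The polynomials for which the first $i$ coefficients vanish form a subspace of dimension at least $28-i$. Choosing $R_{27},R_{26},\dots,R_0$ in turn, we obtain a basis with
\[R_i(f(t),t^2)=O(t^{12-i})\qquad\text{for $0\le i\le27$.}\]

Let $q$ be one of the given integers, let $t:=\sqrt q$, and let $p$ be the integer nearest to $f(t)$. Then $p=O(q)$. By the mean value theorem,
\[R_i(p,q)=R_i(f(t),t^2)+O(q^5\cdot q^{-13})=O(t^{12-i})+O(t^{-16})=O(t^{12-i}).\]
Since $\sum_{i=0}^{27}(12-i)=-42$, we have $\prod_iR_i(p,q)=O(q^{-21})$. The numbers $R_i(p,q)$ are the values of $28$ linearly independent linear forms at the nonzero integer vector $z=(p^aq^b)_{a+b\le6}$, and $\|z\|=O(q^6)$. By Lemma~\ref{lem:subspace} with $\eta=1$, infinitely many of these vectors lie in one proper subspace of $\Q^{28}$.

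Thus some nonzero $R\in\Q[X,Y]$ of degree at most $6$ vanishes at infinitely many of the points $(p,q)$. Let $R^*$ be its homogeneous part of highest degree. Since $p/q\to\alpha$, the nonzero polynomial $R^*(X,1)$ vanishes at $\alpha$.
\end{proof}

\begin{thm}\label{thm:sixth}
For every $\epsilon\in(0,1/6)$ there is an integer $k_1$ such that, for $k\ge k_1$ and $P\in\{F_k,H_k\}$, there is no $(P,(1/6-\epsilon)k)$-sequence.
\end{thm}

\begin{proof}
Let $k\ge43$ and $\gamma:=(1/6-\epsilon)k$. Suppose that a $(P,\gamma)$-sequence exists, and apply Lemma~\ref{lem:split}. We show that the patterns contribute almost nothing to the second sum in \eqref{eq:m}. The vector $\nu$ must then account for this sum, which makes it too uneven to satisfy \eqref{eq:energy}.

Let $v\in\mathcal V$. We have $\beta-1/2\ge k/3-1>13$. By \eqref{eq:traces} and Lemma~\ref{lem:roots}, the series $f(t)=t^2\sum_jv_jy_j(1/t)^2$ satisfies the hypothesis of Lemma~\ref{lem:degree}. Its coefficient of $t^2$ is $\sum_jv_ja_j^2=\sum_jv_j(2+2\cos2\theta_j)$. Writing $\zeta:=e^{2\pi i/h}$, we conclude that
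\[\alpha_v:=\sum_jv_j\cos2\theta_j=\frac12\sum_jv_j(\zeta^j+\zeta^{-j})\]
has degree at most $6$. So its stabiliser $S$ in the Galois group $(\Z/h\Z)^\times$ of $\Q(\zeta)$ has index at most $6$. Averaging over $S$ gives
\begin{equation}\label{eq:average}
|\alpha_v|\le\sum_jv_j\,\Big|\frac1{|S|}\sum_{u\in S}\zeta^{uj}\Big| .
\end{equation}

We bound the inner averages by the usual estimate for Gauss periods. Let $r=r_j$ be the multiplicative order of $\zeta^j$, and let $S'$ be the image of $S$ in $(\Z/r\Z)^\times$. Then $|S'|\ge\varphi(r)/6$, where $\varphi$ is Euler's function. For $x\in\Z/r\Z$ put $T(x):=\sum_{u\in S'}\zeta^{jux}$. Parseval's identity gives $\sum_x|T(x)|^2=r|S'|$. Since $T(x)=T(1)$ for every $x\in S'$, we have $|T(1)|\le\sqrt r$. The $j$th average in \eqref{eq:average} equals $T(1)/|S'|$, so its absolute value is at most
\[b_j:=\frac{6\sqrt{r_j}}{\varphi(r_j)} .\]
This bound does not depend on $v$.

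Each divisor $r$ of $h$ equals $r_j$ for at most $\varphi(r)$ values of $j$, and $0\le m_j-\nu_j\le2/h$. By \eqref{eq:split} and \eqref{eq:average},
\[\Big|\sum_j(m_j-\nu_j)\cos2\theta_j\Big|\le\sum_{v\in\mathcal V}\omega_v|\alpha_v|\le\sum_j(m_j-\nu_j)b_j\le\frac{12}{h}\sum_{r\mid h}\sqrt r=:\rho_k .\]
The integer $h$ has $O(h^{1/4})$ divisors, with an absolute implied constant, so $\rho_k\to0$ as $k\to\infty$. We may assume that $\rho_k<1/2$. By \eqref{eq:m},
\[\Big|\sum_j\nu_j\cos2\theta_j\Big|\ge\frac12-\rho_k .\]
In particular, $\sigma:=\sum_j\nu_j$ lies in $(0,1]$.

Put $\nu_0:=0$ and $\theta_0:=0$. The vectors $\one$ and $(\cos2\theta_j)_{0\le j\le k}$ of $\R^h$ are orthogonal, and their squared norms are $h$ and $h/2$. By Bessel's inequality,
\[h\|\nu\|^2\ge\sigma^2+2(1/2-\rho_k)^2\ge\sigma^2\big(1+2(1/2-\rho_k)^2\big).\]
Together with \eqref{eq:energy}, this gives
\[\frac23+2\epsilon=\frac{k-2\gamma}{k}\le\frac{1+1/k}{1+2(1/2-\rho_k)^2}.\]
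The right-hand side tends to $2/3$ as $k\to\infty$, so the inequality fails for all large $k$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:defect} and~\ref{thm:excess}}
\label{sec:proofs}

It remains to show that graphs of small defect or small excess form $(P,\gamma)$-sequences. For a regular graph on $n$ vertices, the \emph{nontrivial} eigenvalues are the $n-1$ eigenvalues of $A$ on the orthogonal complement of $\one$. We write $J$ for the all-ones matrix.

In the next lemma, the bound $|F_k(\lambda)|\le\delta$ is classical. On its own it would give the exponent $1/6$ in Theorem~\ref{thm:defect}. The bound on the sum of squares raises this to $1/3$.

\begin{lem}\label{lem:defect}
Let $\Delta$ be large, and let $G$ be a graph with maximum degree at most $\Delta$, diameter at most $k$ and order $n=M(\Delta,k)-\delta$, where $\delta<q^{\lfloor k/2\rfloor}$. Then $G$ is $\Delta$-regular and has girth greater than $2\lceil k/2\rceil$. Its nontrivial eigenvalues satisfy
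\[|F_k(\lambda)|\le\delta\qquad\text{and}\qquad\sum_\lambda F_k(\lambda)^2=O(nq\delta).\]
\end{lem}

\begin{proof}
A breadth-first search from a vertex of degree less than $\Delta$ would give $\delta\ge q^{k-1}$. So $G$ is $\Delta$-regular.

Fix a vertex $x$. Let $V_i$ be the set of vertices at distance at most $i$ from $x$, and let $\delta_i:=M(\Delta,i)-|V_i|\ge0$. The set $V_i$ spans at least $|V_i|-1$ edges, so at most $(\Delta-2)|V_i|+2$ edges leave it. Thus $|V_{i+1}|\le q|V_i|+2$. Since $M(\Delta,i+1)=qM(\Delta,i)+2$, we get $\delta_{i+1}\ge q\delta_i$. As $\delta_k=\delta$,
\begin{equation}\label{eq:deltas}
\delta_i\le\delta q^{i-k}\qquad\text{for $0\le i\le k$.}
\end{equation}
In particular, the integer $\delta_{\lceil k/2\rceil}$ is $0$. So the non-backtracking walks of length at most $\lceil k/2\rceil$ from $x$ have distinct ends. This holds for every $x$, which proves the bound on the girth.

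By \eqref{eq:walks}, the symmetric matrix $B:=F_k(A)-J$ is nonnegative and has row sums $\delta$. On the orthogonal complement of $\one$ its eigenvalues are the numbers $F_k(\lambda)$ with $\lambda$ nontrivial. Hence $|F_k(\lambda)|\le\delta$. By \eqref{eq:near}, every nontrivial eigenvalue is therefore $O(\sqrt q)$.

Since $\sum_\lambda F_k(\lambda)^2\le\tr B^2$, it remains to show that each column of $B$ has squared norm $O(q\delta)$. Let $f_i$ be column $x$ of $F_i(A)$, and let $w_i$ be $f_i$ minus the characteristic vector of $V_i$. The vector $w_i$ is nonnegative, and its entries sum to $\delta_i$. Also $w_1=0$, and $w_k$ is column $x$ of $B$. For $1\le i<k$ we have $f_{i+1}=Af_i-qf_{i-1}$, so entrywise
\[w_{i+1}\le f_{i+1}\le Af_i\le\Delta\one+Aw_i .\]
Taking the inner product with $w_{i+1}$ gives
\[\|w_{i+1}\|^2\le\Delta\delta_{i+1}+\tfrac12\|w_{i+1}\|^2+\tfrac12\|Aw_i\|^2 .\]
Splitting $w_i$ into a multiple of $\one$ and a vector orthogonal to $\one$ gives
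\[\|Aw_i\|^2\le\Delta^2\delta_i^2/n+O(q)\|w_i\|^2 .\]
Since $\delta_i\le n$, these two inequalities and \eqref{eq:deltas} yield
\[\|w_{i+1}\|^2\le O(\delta q^{i+2-k})+O(q)\|w_i\|^2 .\]
By induction $\|w_i\|^2=O(\delta q^{i+1-k})$ for $1\le i\le k$. The case $i=k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
Write $M:=M(\Delta,k)=(1+o(1))q^k$ and $\delta:=M-N(\Delta,k)$.

We begin with the second assertion. We may assume that $\epsilon<1/3$. Let $k\ge2/\epsilon$, and suppose that $\delta<M^{1/3-\epsilon}$ for infinitely many $\Delta$. When $\Delta$ is large, Lemma~\ref{lem:defect} applies to the corresponding extremal graphs. By Markov's inequality, all but $o(n)$ of their eigenvalues satisfy
\[|F_k(\lambda)|\le\sqrt{q\delta}\,\log q\le q^{(1/6-\epsilon/2)k+1/2+o(1)}\le q^{(1/6-\epsilon/4)k+o(1)} .\]
So these graphs form an $(F_k,(1/6-\epsilon/4)k)$-sequence. By Theorem~\ref{thm:sixth}, this is impossible once $k$ is at least some $k_0(\epsilon)$.

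Now let $k\ge3$ be arbitrary. We claim that there is $c_k>0$ such that $\delta\ge M^{c_k}$ for all large $\Delta$. Otherwise $\delta\le q^{o(1)}$ along a sequence of degrees tending to infinity. By Lemma~\ref{lem:defect}, the extremal graphs then form an $(F_k,0)$-sequence, contrary to Theorem~\ref{thm:zero}.

The first assertion follows, with $c$ the minimum of $1/4$ and the finitely many $c_k$ with $3\le k<k_0(1/12)$.
\end{proof}

\begin{lem}\label{lem:excess}
Let $G$ be a $\Delta$-regular graph of girth at least $g$ and order $n=M^*(\Delta,g)+e$. Let $P:=F_k$ if $g=2k+1$, and let $P:=H_k$ if $g=2k+2$. After discarding at most $1+4n/\Delta$ eigenvalues of $G$, the rest satisfy $\sum_\lambda P(\lambda)^2\le ne$.
\end{lem}

\begin{proof}
Suppose that $g=2k+1$. By \eqref{eq:walks}, $J-F_k(A)$ is a symmetric $0/1$ matrix with row sums $e$. Its square has trace $ne$, so the nontrivial eigenvalues satisfy the inequality.

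Suppose that $g=2k+2$. For an edge $uv$, let $s_{uv}$ be the sum of columns $u$ and $v$ of $H_k(A)$. Lift $uv$ to the universal covering tree of $G$. By \eqref{eq:walks}, the entry of $s_{uv}$ at a vertex $x$ is the number of lifts of $x$ within distance $k$ of an end of the lifted edge. Two such lifts would be at distance at most $2k+1<g$, which is impossible. So $s_{uv}$ is a $0/1$ vector with $M^*(\Delta,g)$ ones, and $\|\one-s_{uv}\|^2=e$.

Let $z$ be a unit eigenvector orthogonal to $\one$, with eigenvalue $\lambda$. Then
\[\sum_{uv\in E(G)}\langle z,\one-s_{uv}\rangle^2=H_k(\lambda)^2\sum_{uv\in E(G)}(z_u+z_v)^2=(\Delta+\lambda)H_k(\lambda)^2 .\]
Summing over an orthonormal basis of such eigenvectors, we find that the nontrivial eigenvalues satisfy
\[\sum_\lambda(\Delta+\lambda)H_k(\lambda)^2\le e\,|E(G)|=\tfrac12\Delta ne .\]
Every term on the left is nonnegative. Since $\tr A^2=n\Delta$, at most $4n/\Delta$ eigenvalues are less than $-\Delta/2$. Discarding these and the trivial eigenvalue gives the result.
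\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:excess}]
Let $k:=\lfloor(g-1)/2\rfloor$, and let $P$ be as in Lemma~\ref{lem:excess}. The assumptions on $g$ give $k\ge3$ if $P=F_k$, and $k\ge6$ if $P=H_k$. Also $g>2\lceil k/2\rceil$. Write $M^*:=M^*(\Delta,g)=\Theta(q^k)$ and $e:=n(\Delta,g)-M^*$. By Lemma~\ref{lem:excess} and Markov's inequality, all but $o(n)$ eigenvalues of an extremal graph satisfy $|P(\lambda)|\le\sqrt e\,\log q$.

Let $0<\epsilon<1/3$. If $e<(M^*)^{1/3-\epsilon}$ for infinitely many $\Delta$, then we obtain a $(P,(1/6-\epsilon/2)k)$-sequence. Theorem~\ref{thm:sixth} excludes this when $g$ is large, which proves the second assertion. If $e\le q^{o(1)}$ along a sequence of degrees tending to infinity, then we obtain a $(P,0)$-sequence, which Theorem~\ref{thm:zero} excludes. So for each admissible $g$ there is $c_g>0$ such that $e\ge(M^*)^{c_g}$ for all large $\Delta$. We may take $c_g=1/4$ for all but finitely many $g$, and the first assertion follows.
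\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

Our proofs give no explicit threshold for $\Delta$, since Roth's theorem and the Subspace Theorem are ineffective. They also say nothing about fixed degree and growing diameter, because they rely on expanding the roots of $F_k$ in powers of $\sqrt q$. We expect that the restriction to large degree can be removed.

\begin{conjecture}
There is a constant $c>0$ such that $N(\Delta,k)\le M(\Delta,k)-M(\Delta,k)^c$ for all $\Delta\ge3$ and all $k\ge3$.
\end{conjecture}

We have not obtained a polynomial gap for diameter $2$, girth $5$ or girth $10$. In the first two cases $m=(1/2,1/2)$, so there is no imbalance between the clusters to exploit. For girth $10$ the obstacle is arithmetic. If $q$ and $p$ are Fibonacci numbers two places apart, then $H_4(\sqrt p)=p^2-3pq+q^2=\pm1$. Thus, for infinitely many degrees, there are algebraic integers of degree at most $2$ of just the kind that Roth's theorem excludes when $k\ge6$.

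Finally, for large fixed $k$, Theorem~\ref{thm:defect} and \cite{CK} place the smallest defect between $M(\Delta,k)^{1/3-\epsilon}$ and $o(M(\Delta,k))$. It would be interesting to know whether the exponent $1/3$ can be replaced by $1$.

\end{document}
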